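# Almost All Covers Have Generic Rank – Spatial Coupling and Lück Approximation in Positive Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** An action of a group $\Gamma$ on $n$ points turns a matrix $A$ over the group ring $K[\Gamma]$ into a sparse matrix over the field $K$. The Lück approximation problem asks whether the rank of this matrix, divided by $n$, approaches a value that depends only on $A$. In characteristic zero this is known. In positive characteristic the spectral proofs are unavailable, already for free groups.

We solve the problem over every field for uniformly random actions of free groups and of closed orientable surface groups of genus at least two. The limit is the rank $\rho(A)$ of $A$ over a division ring of formal series. For free groups the rank is $n\rho(A)-O(\log n)$ with high probability, and this error term is optimal. As a by-product, a sparse random graph with arbitrary prescribed degrees has, over every field, adjacency rank equal to twice its matching number up to $o(n)$.

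The main tool is spatial coupling, which Walzer [Wal21] used to make hypergraphs peelable up to their orientability threshold. We use it to prove a Hall-type orientability theorem for systems of linear maps on a graph. Whenever peeling gets stuck, we unroll the system along a line and continue with the profile of a travelling front.

## 1 Introduction

Let $K$ be a field, $\Gamma$ a finitely generated group and $A=\sum_\gamma A_\gamma\gamma$ an $a\times b$ matrix over $K[\Gamma]$, where $A_\gamma\in K^{a\times b}$. Given a right action of $\Gamma$ on a set $\Omega$ of size $n$, replace every group element by its permutation matrix. The result is the linear map
$$A_\Omega\colon (K^b)^\Omega\to(K^a)^\Omega,\qquad (A_\Omega f)(\omega)=\sum_\gamma A_\gamma f(\omega\gamma).$$

The *Lück approximation problem* concerns sequences of actions in which each $\gamma\neq1$ fixes $o(n)$ points. It asks whether $\frac1n\operatorname{rank}A_\Omega$ tends to a limit determined by $A$. In characteristic zero the answer is yes [Lüc94, ES05, Jai19a]. The version in positive characteristic is raised in [Lüc16, Jai19b]. To our knowledge it has not been settled even for two independent random permutations over $\mathbb F_2$.

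Throughout, $\Gamma$ is either a free group of finite rank or the fundamental group of a closed orientable surface of genus $g\ge2$. These groups are residually torsion-free nilpotent and therefore carry a bi-invariant total order, which we fix. The formal sums $\sum c_\gamma\gamma$ with well-ordered support form the Malcev–Neumann division ring $K((\Gamma))$ [Neu49].

The *generic rank* $\rho(A)$ is the rank of $A$ over $K((\Gamma))$. For free groups it is the least $r$ such that $A$ is a product of an $a\times r$ and an $r\times b$ matrix over $K[\Gamma]$ [Lew74]. The *defect*
$$\delta(\Omega):=n\rho(A)-\operatorname{rank}A_\Omega$$
is known to be non-negative (see Lemma 4.2). Our main result is that it is small for almost all actions.

**Theorem 1.1.** *Let $K$ be any field and $A$ a matrix over $K[\Gamma]$. Let $\Omega_n$ be uniformly random among all actions of $\Gamma$ on $[n]=\{1,\dots,n\}$.*

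*(i) If $\Gamma$ is free, there are $C,c>0$ such that for all $n\ge2$ and $t\ge0$*
$$\Pr[\delta(\Omega_n)\ge t]\le\min\{\,n^C2^{-t},\ C^n n^{-ct}\,\}.$$

*(ii) If $\Gamma$ is a surface group, then $\Pr[\delta(\Omega_n)\ge\varepsilon n]\to0$ for every $\varepsilon>0$.*

*In both cases $\frac1n\operatorname{rank}A_{\Omega_n}\to\rho(A)$ in probability.*

So for free groups the defect is $O(\log n)$ with high probability (whp), and a linear defect has probability $n^{-\Omega(n)}$. Neither order can be improved in general. For $A=1-s$ with a generator $s$, the defect is the number of cycles of a random permutation.

The theorem is about almost all actions. It makes no claim about every sequence of actions.

### 1.1 Consequences for Covers and Sparse Graphs

**Homology of random covers.** Let $X$ be a finite connected cell complex with a homomorphism $\pi_1(X)\to\Gamma$. The action $\Omega_n$ defines an $n$-sheeted cover $X_n$ of $X$. Its coboundary maps arise from fixed matrices $\partial_i$ over $K[\Gamma]$ by substituting permutations. If $X$ has $c_i$ cells of dimension $i$, put $\beta_i:=c_i-\rho(\partial_i)-\rho(\partial_{i+1})$. Applying Theorem 1.1 to each $\partial_i$ gives the following.

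**Corollary 1.2.** *Over every field $K$, whp $\dim H_i(X_n;K)=\beta_in+o(n)$. If $\Gamma$ is free, the error is $O(\log n)$.*

**Adjacency matrices.** The method also applies where no group is present. Let $\mu(G)$ be the size of a largest matching of a graph $G$.

**Theorem 1.3.** *Let $G$ be uniformly random among the simple graphs on $[n]$ with any feasible degree sequence of sum $O(n)$. Over every fixed field $K$, the adjacency matrix of $G$ has rank $2\mu(G)+o(n)$ whp. If $K$ is finite, this holds simultaneously for all symmetric matrices over $K$ with the same zero pattern.*

### 1.2 Connection to Hashing and Coding Theory

In multiple-choice hashing, an *orientation* places each key in one of its buckets without overloading any. It exists exactly when Hall's condition holds. *Peeling* is the greedy search for an orientation, and on fully random hypergraphs it fails well before Hall's condition does. Walzer [Wal21] closed this gap by laying the hypergraph out along a line, so that peeling can start at the border and move inwards. This *spatial coupling* comes from coding theory [FZ99, KRU15].

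For free $\Gamma$, the kernel of $A_\Omega$ is a sparse linear code obtained by lifting a small graph. Each permutation may occur many times in $A$, inside arbitrary words. An edge of the graph therefore has to carry a whole vector of symbols, and Hall's condition has to range over subspaces. We need a notion of orientation for this setting.

### 1.3 New Results

**Definition 1.4 (Network).** A *network* $N$ over $K$ consists of

- a finite directed multigraph $(V,E)$, with loops allowed;
- finite-dimensional $K$-spaces $U_v$ for $v\in V$ and $W_e$ for $e\in E$;
- for each edge $e$ from $u$ to $v$, linear maps $\alpha_e\colon U_u\to W_e$ and $\beta_e\colon U_v\to W_e$ at its two *ends*.

A *solution* is a family of vectors $x_v\in U_v$ with $\alpha_ex_u=\beta_ex_v$ for every edge. The dimension of the solution space is $\operatorname{nul}(N)$.

A *subnetwork* is a choice of subspaces $U'_v\subseteq U_v$ and $W'_e\subseteq W_e$ respected by all maps. We put
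$$\chi(N):=\sum_v\dim U_v-\sum_e\dim W_e,\qquad \operatorname{ex}(N):=\max_{N'\subseteq N}\chi(N').$$

Networks are Friedman's sheaves on graphs, and $\operatorname{ex}$ is his maximum excess [Fri15]. Counting unknowns and equations gives $\operatorname{nul}(N)\ge\operatorname{ex}(N)\ge0$.

**Definition 1.5 (Orientation).** Choose ordered linear coordinates on every $U_v$ and every $W_e$. Let $\varphi\colon U_v\to W_e$ be the map at some end, and write $y=\varphi(x)$. Coordinate $i$ of $v$ *fits* coordinate $j$ of $e$ at this end if, for some $c\in K\setminus\{0\}$,
$$y_1,\dots,y_{j-1}\ \text{ and }\ y_j-cx_i\quad\text{are linear functions of }x_1,\dots,x_{i-1}.$$

An *orientation* consists of such coordinates and an injective assignment of some vertex coordinates to edge coordinates that they fit, each at a specified end. Unassigned vertex coordinates are called *seeds*. The least possible number of seeds is $\operatorname{sd}(N)$.

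Our main technical result is the following.

**Theorem 1.6.** *Every network over every field satisfies $\operatorname{sd}(N)=\operatorname{ex}(N)$.*

If all spaces are one-dimensional, this is an instance of the deficiency form of Hall's theorem.

We use orientations to show that $\operatorname{nul}$ is rarely much larger than $\operatorname{ex}$, in two settings. A *random $n$-lift* of $N$ has $n$ copies of each vertex. For each edge, the copies of its two ends are joined by an independent uniformly random bijection, and all spaces and maps are inherited.

The class $\mathcal N(n,m,\Delta,\ell)$ consists of the networks on vertex set $[n]$ with $m$ edges and maximum degree at most $\Delta$, where $U_v=K^{d_v}$ with $d_v\le\Delta$ and $W_e=K^\ell$. A member is specified by the numbers $d_v$, an ordered list of ends at each vertex with their directions and matrices, and a bijection from outgoing to incoming ends. Smaller edge spaces can be padded to $K^\ell$ without changing $\operatorname{nul}$ or $\operatorname{ex}$.

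**Theorem 1.7.** *Let $K=\mathbb F_q$.*

*(i) A random $n$-lift $N_n$ of a network $N$ satisfies*
$$\mathbb E\big[q^{\operatorname{nul}(N_n)}\big]\le(n+1)^{2\sum_e|W_e|}\;q^{\,n\operatorname{ex}(N)}.$$

*(ii) For $\Delta,\ell\ge1$ there is $C=C(q,\Delta,\ell)$ such that, for all $n,m\ge1$ and $t\ge0$, at most $C^n n^{m-t/\ell}$ members of $\mathcal N(n,m,\Delta,\ell)$ satisfy $\operatorname{nul}-\operatorname{ex}\ge t$.*

### 1.4 Comparison with Previous Work

In characteristic zero, the convergence in Theorem 1.1 follows from [Jai19a], because random actions have few fixed points (for surfaces, see [MP23]). This gives an error of $o(n)$. We are not aware of an earlier logarithmic bound for general $A$, even over $\mathbb Q$.

In positive characteristic, approximation theorems are known for amenable groups [LLS11], for $p$-adic analytic towers [BLLS14], and for the homology of right-angled Artin groups and their kernels [AOS21, FHL24]. For our groups it is known that $\delta\ge0$ and that suitably constructed actions have defect $o(n)$ [Jai21, AOS24]. These constructions do not apply to random actions. Friedman [Fri15] showed that nullity and excess agree on covers of large girth once every edge is multiplied by its own indeterminate. In our setting there are no such indeterminates.

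For sparse random matrices, the real rank of adjacency matrices was studied in [BLS11]. Rank formulas over arbitrary fields are known for matrices with prescribed row and column degrees [CEGHR20], for weighted Erdős–Rényi graphs [HMZ25a], and for a class of weighted configuration models [HMZ25b]. Theorem 1.3 assumes only bounded average degree, and over a finite field it allows the weights to be chosen after the graph.

### 1.5 The Role of Spatial Coupling

An orientation can be built by peeling as long as some edge sees different subspaces at its two ends. When no such edge exists, we place copies of the network along $\mathbb Z$ and let one edge lead from each copy to the next. Starting from a half of this chain, we find a *front* between the part that has been dealt with and the part that remains.

Moving the front by one position sweeps over a finite network, its *profile*. The profile still satisfies Hall's condition, it is simpler than the original network, and its orientations are orientations of the original network. So coupling is only a device in the proof, and the random covers themselves are never modified.

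Several ingredients have precedents. Modularity of $\chi$ and the behaviour of the excess under covers are due to Friedman [Fri15]. Our choice of front is akin to Langton's semistable reduction [Lan75] and to Hirai's optimisation over lattices [Hir19]. Repeated passage to abelian covers appears in the work of Weist [Wei13] and Kielak [Kie20].

First moments of random lifts underlie Bowen's $f$-invariant [Bow10] and Vontobel's description of the Bethe entropy [Von13]. Shomroni and Ta Shma [ST26] use polymatroid inequalities, similar in spirit to Lemma 3.1, to bound numbers of fixed points. Thinning a planar graph along a dual forest is a standard idea in the theory of treeability [CGMT21].

### 1.6 Outline

Section 2 proves Theorem 1.6, and Section 3 derives Theorem 1.7. Section 4 translates matrices over group rings into networks and treats free groups. Surface groups need a further rerouting argument, given in Section 5. Section 6 proves Theorem 1.3.

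## 2 Peeling and the Coupled Chain

Coordinates on a space $U$ define a complete flag $U^i=\{x\mid x_1=\dots=x_{i-1}=0\}$, and every complete flag arises in this way. Coordinate $i$ fits coordinate $j$ under $\varphi\colon U\to W$ exactly when
$$\varphi(U^i)\subseteq W^j,\qquad\varphi(U^{i+1})\subseteq W^{j+1},\qquad\varphi(U^i)\not\subseteq W^{j+1}.\tag{1}$$

Suppose that $\varphi$ induces a map $U'/U''\to W'/W''$ between subquotients. If (1) holds for the induced map, then it holds for $\varphi$ and the preimages of the four subspaces. We refer to this as *lifting*.

**Lemma 2.1.** *Let $N$ be a network.*

*(i) $\operatorname{sd}(N)\ge\operatorname{ex}(N)$.*

*(ii) $\operatorname{sd}(N)\le\operatorname{sd}(N')+\operatorname{sd}(N/N')$ for every subnetwork $N'$.*

*(iii) The subnetworks that maximise $\chi$ are closed under sums and intersections.*

*Proof.* (i) Fix an orientation and a subnetwork $N'$. Call a coordinate *leading* if it is the first non-zero coordinate of some vector in the corresponding space of $N'$. A subspace of dimension $d$ has $d$ leading coordinates. By (1), an assigned leading vertex coordinate is assigned to a leading edge coordinate. Hence there are at least $\chi(N')$ seeds.

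(ii) In each space, take the preimage of the flag chosen for $N/N'$ and continue it with the flag chosen for $N'$. Both assignments lift, and they use disjoint coordinates.

(iii) The dimension formula for subspaces gives
$$\chi(N'+N'')+\chi(N'\cap N'')=\chi(N')+\chi(N''),\tag{2}$$
which implies the claim. ∎

**Definition 2.2 (Coupled Chain).** Fix an edge $e_0$ of $N$. The *coupled chain* $\hat N$ has vertices $(v,z)$ and edges $(e,z)$ for all *positions* $z\in\mathbb Z$. If $e$ leads from $u$ to $v$, then $(e,z)$ leads from $(u,z)$ to $(v,z)$, except that it leads to $(v,z+1)$ if $e=e_0$. Spaces and maps are inherited from $N$.

For a subnetwork $F$ of $\hat N$ and $o\in V\cup E$, let $F_{o,z}$ be its space at $(o,z)$. The *shift* is defined by $(\sigma F)_{o,z}:=F_{o,z-1}$.

Let $T_z$ have the full space at all positions up to $z$ and the zero space elsewhere. It is a subnetwork, because no edge has a larger position than one of its endpoints. Let $\mathcal F$ be the set of subnetworks $F$ with $T_0\subseteq F\subseteq T_z$ for some $z$.

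A *front* is a member $F\in\mathcal F$ with $F\subseteq\sigma F$. Its *profile* is $P:=\sigma F/F$. Only finitely many spaces of $P$ are non-zero, so we regard $P$ as a finite network.

**Lemma 2.3.**

*(i) The profile $P$ of any front satisfies $\operatorname{sd}(N)\le\operatorname{sd}(P)$. For each $o\in V\cup E$, the dimensions of the spaces $P_{o,z}$ add up to the dimension of the space of $N$ at $o$.*

*(ii) If $\operatorname{ex}(N)=0$, then some front has a profile with $\operatorname{ex}(P)=0$.*

*Proof.* (i) As $z$ increases, $F_{o,z}$ descends from the full space to zero, with successive quotients $P_{o,z}$. Flags in these quotients therefore concatenate to a complete flag at $o$. This identifies the coordinates of $P$ with those of $N$. Every map of $P$ is induced by the corresponding map of $N$, so an assignment for $P$ lifts to one for $N$.

(ii) We first show that every finitely supported subnetwork of $\hat N$ has $\chi\le0$. For large $L$, such a subnetwork is also a subnetwork of the cyclic chain with positions in $\mathbb Z/L\mathbb Z$. By Lemma 2.1 (iii), the cyclic chain has a largest maximiser of $\chi$. This maximiser is shift-invariant, so it consists of $L$ copies of a subnetwork of $N$. Its value is at most $L\operatorname{ex}(N)=0$.

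Now define a potential on $\mathcal F$ by
$$\psi(F):=\chi(F/T_0).$$
It is integer-valued, satisfies (2), and obeys $\psi(\sigma F)=\psi(F)+\chi(N)$.

The potential is bounded above. Indeed, the vertex spaces of $F$ at positions $\ge1$ and its edge spaces at positions $\ge0$ form a finitely supported subnetwork. Its value of $\chi$ is $\psi(F)-\sum_e\dim W_e$, and this is at most $0$.

Among the maximisers of $\psi$, choose $F$ such that $F/T_0$ has the least total dimension. Then $\sigma F$ maximises $\psi$ among the members of $\mathcal F$ that contain $T_1$. Since $F+\sigma F$ contains $T_1$, we obtain
$$\psi(F\cap\sigma F)=\psi(F)+\psi(\sigma F)-\psi(F+\sigma F)\ge\psi(F).$$
Minimality forces $F\cap\sigma F=F$, so $F$ is a front.

Every subnetwork of its profile has the form $F'/F$ with $F'\in\mathcal F$. It satisfies $\chi(F'/F)=\psi(F')-\psi(F)\le0$. ∎

*Proof of Theorem 1.6.* By Lemma 2.1 (i) it remains to show $\operatorname{sd}(N)\le\operatorname{ex}(N)$. We use lexicographic induction on the pair
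$$\Big(\sum_v(\dim U_v)^2+\sum_e(\dim W_e)^2,\ \ \text{number of ends with a non-zero map}\Big).$$
If all $U_v$ vanish, there is nothing to prove. Otherwise one of three steps applies.

**Seeding.** Suppose $\operatorname{ex}(N)>0$. The smallest maximiser $M$ of $\chi$ has a non-zero space $M_v$ at some vertex $v$. Obtain $N'$ from $N$ by replacing $U_v$ with a hyperplane that does not contain $M_v$. Then $N'$ contains no maximiser, so $\operatorname{ex}(N')\le\operatorname{ex}(N)-1$. Since $\operatorname{sd}(N/N')=1$, Lemma 2.1 (ii) and induction give the claim.

**Peeling.** Suppose $\operatorname{ex}(N)=0$ and the two maps of some edge $e$ have different images. Name them $\varphi\colon U_v\to W_e$ and $\varphi'$ such that $\operatorname{im}\varphi\not\subseteq\operatorname{im}\varphi'$. Choose a hyperplane $W'\subset W_e$ that contains $\operatorname{im}\varphi'$ but not $\operatorname{im}\varphi$.

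Replacing $W_e$ by $W'$ and $U_v$ by $\varphi^{-1}(W')$ gives a subnetwork $N'$, which has excess $0$. The quotient $N/N'$ consists of two lines and an isomorphism between them, so it needs no seed. Lemma 2.1 (ii) and induction give $\operatorname{sd}(N)=0$.

**Coupling.** Suppose $\operatorname{ex}(N)=0$ and the two maps of every edge $e$ have the same image $I_e$. We claim that the edges with $I_e\ne0$ contain a cycle. Here directions are ignored, and loops and parallel edges count as cycles.

If they do not, they form a forest, which we root so that some root has $U_v\neq0$. For each edge of the forest, $\dim I_e$ is at most the dimension at its endpoint further from the root. The subnetwork with spaces $U_v$ and $I_e$ then has $\chi>0$, a contradiction.

Choose $e_0$ on such a cycle and let $P$ be the profile from Lemma 2.3 (ii). By Lemma 2.3 (i), it suffices to show that $P$ precedes $N$ in the induction. If some space of $N$ is split over several positions, the sum of squared dimensions decreases.

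Otherwise that sum is unchanged, and each non-zero space $o$ appears at a single position $z(o)$. Every non-zero map of $N$ then has at most one non-zero copy in $P$, and zero maps have none. If both maps of an edge $e$ from $u$ to $v$ have a non-zero copy, then $z(v)-z(u)$ equals $1$ for $e=e_0$ and $0$ otherwise. This cannot hold for all edges of the cycle. Hence the number of non-zero maps decreases. ∎

## 3 Counting Solutions Along an Orientation

Let $K=\mathbb F_q$ and let $Q$ be a power of $q$. After extending scalars to $\mathbb F_Q$, a network has $Q^{\operatorname{nul}(N)}$ solutions, and its orientations remain orientations. For a solution $x$, we write $y_e$ for the common value at the two ends of $e$.

**Lemma 3.1.** *Fix an orientation of $N$ with $k$ seeds, and a probability distribution $\nu_e$ on each $W_e\otimes\mathbb F_Q$. There are probability distributions $p_v$ on the spaces $U_v\otimes\mathbb F_Q$ such that every solution $x$ over $\mathbb F_Q$ satisfies*
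$$\prod_e\nu_e(y_e)\le Q^k\prod_vp_v(x_v).$$
*The distribution $p_v$ depends only on the coordinates and the assignment at $v$, and on the map, the edge coordinates and the distribution $\nu_e$ at each end at $v$.*

*Proof.* Write $\nu_e(y)=\prod_j\nu_e(y_j\mid y_1,\dots,y_{j-1})$. Conditional distributions on events of probability zero are taken to be uniform.

We define $p_v(x)$ as a product with one factor for each coordinate $i$ of $v$. A seed contributes $1/Q$. If $i$ is assigned to coordinate $j$ of $e$ at an end with map $\varphi$, it contributes $\nu_e(y_j\mid y_1,\dots,y_{j-1})$, where $y=\varphi(x)$.

Once $x_1,\dots,x_{i-1}$ are fixed, so are $y_1,\dots,y_{j-1}$, and $x_i\mapsto y_j$ is a bijection of $\mathbb F_Q$. The $i$-th factor is thus a probability distribution for $x_i$ given its predecessors. Hence $p_v$ is a probability distribution.

Since the assignment is injective, $Q^k\prod_vp_v(x_v)$ is a product of some of the factors that make up $\prod_e\nu_e(y_e)$. The remaining factors are at most $1$. ∎

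*Proof of Theorem 1.7 (i).* Take $Q=q$. By Theorem 1.6, $N$ has an orientation with $k=\operatorname{ex}(N)$ seeds. Every $n$-lift inherits one with $nk$ seeds.

Consider a family $x=(x_{v,\omega})$ with $x_{v,\omega}\in U_v$ for $v\in V$ and $\omega\in[n]$. It solves some lift only if, for each $e$, the $n$ values at the two ends have the same empirical distribution $\nu_e$. In that case it solves $N_n$ with probability
$$\prod_e\frac{\prod_y(n\nu_e(y))!}{n!}\le\prod_e\Big((n+1)^{|W_e|}\prod_y\nu_e(y)^{n\nu_e(y)}\Big),$$
by the standard bound on multinomial coefficients [CT06, Thm. 11.1.3].

Apply Lemma 3.1 to any lift that $x$ solves, using $\nu_e$ on all copies of $e$. The probability is then at most
$$(n+1)^{\sum_e|W_e|}\,q^{nk}\prod_{v,\omega}p_v(x_{v,\omega}).$$
The distributions $p_v$ depend on $(\nu_e)_e$ but not on the lift. For fixed $(\nu_e)_e$, the last product therefore sums to at most $1$ over $x$. There are at most $(n+1)^{\sum_e|W_e|}$ choices of $(\nu_e)_e$. ∎

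For the second part we count solutions over a field that grows with $n$. Each additional dimension of the solution space then weighs a power of $n$.

*Proof of Theorem 1.7 (ii).* We may assume $t\le\Delta n$ and $m\le\Delta n$, as otherwise there is nothing to count. By enlarging $C$ we may also assume $n\ge q^\ell$. Let $Q$ be the largest power of $q$ with $Q^\ell\le n$, so that $Q>n^{1/\ell}/q$.

Choose an optimal orientation over $K$ for every network in the class. The *label* of a vertex $v$ records $d_v$, its list of ends with their directions and matrices, the coordinates at $v$ and at each of these ends, and the assignment at $v$. The number of possible labels is a constant $C_1=C_1(q,\Delta,\ell)$.

Fix the labels of all vertices. They determine the number $k$ of seeds, and by Theorem 1.6 all networks with these labels have excess $k$. We count the pairs $(N,x)$, where $N$ has these labels and $x$ solves $N$ over $\mathbb F_Q$.

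The family $x$ determines the values at all ends. Let $\nu$ be the empirical distribution on $\mathbb F_Q^\ell$ of the values at the $m$ outgoing ends. There are at most $2^{m+Q^\ell}\le2^{m+n}$ possibilities for $\nu$.

Suppose $x$ occurs in some pair. Every network solved by $x$ is given by a value-preserving bijection between outgoing and incoming ends. The number of these is
$$\prod_y(m\nu(y))!\ \le\ m^m\prod_e\nu(y_e)\ \le\ m^mQ^k\prod_vp_v(x_v).$$
The last step is Lemma 3.1 for one such network, with $\nu_e=\nu$ for all $e$.

The distributions $p_v$ depend only on $\nu$ and the labels. Summing over $x$ and $\nu$ shows that there are at most $2^{m+n}m^mQ^k$ pairs.

A network with $\operatorname{nul}-\operatorname{ex}\ge t$ lies in at least $Q^{k+t}$ pairs. Taking all labellings together, the number of such networks is at most
$$C_1^n\,2^{m+n}m^mQ^{-t}\le C_1^n\,2^{m+n}\Delta^m q^t\,n^{m-t/\ell}\le C^nn^{m-t/\ell}.\qquad∎$$

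## 4 From Group Rings to Networks

Write $\mathcal D:=K((\Gamma))$. We use the following published result, which combines [Jai21, Cor. 1.3] with Hughes' uniqueness theorem [Hug70].

**Fact 4.1.** *Let $H$ be a bi-ordered, residually torsion-free nilpotent group and $M$ a matrix over $K[H]$. The rank of $M$ under any homomorphism from $K[H]$ to a division ring is at most its rank over $K((H))$.*

The next lemma is known [AOS24, FHL24]. We recall the short argument.

**Lemma 4.2.** *Every finite action satisfies $\delta(\Omega)\ge0$.*

*Proof.* We may assume that $\Omega$ is transitive, so it consists of the cosets $H\tau_1,\dots,H\tau_n$ of a subgroup $H$. The elements $\tau_i$ form a left basis of $\mathcal D$ over $K((H))$. In this basis, right multiplication by $A$ is a matrix over $K[H]$, and its rank over $K((H))$ is $n\rho(A)$. Sending every element of $H$ to $1$ turns this matrix into $A_\Omega$. Now apply Fact 4.1. ∎

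**Lemma 4.3.** *It suffices to prove the upper bounds on $\delta$ in Theorem 1.1 for finite fields.*

*Proof.* For a commutative ring $R$, the series with coefficients in $R$ form a ring $R((\Gamma))$. A series whose leading coefficient is a unit is invertible in it, by the geometric series [Neu49].

Start with the subring of $K$ generated by the coefficients of $A$ and perform Gaussian elimination over $\mathcal D$. For each of the finitely many pivots, adjoin the inverse of its leading coefficient. We obtain a finitely generated ring $R\subseteq K$ such that $A$ is equivalent over $R((\Gamma))$ to an identity block of size $\rho(A)$, padded with zeros.

The quotient of $R$ by a maximal ideal is a finite field. The reduction $\bar A$ satisfies $\rho(\bar A)=\rho(A)$. Considering minors gives $\operatorname{rank}\bar A_\Omega\le\operatorname{rank}A_\Omega$. So the defect of $A$ is at most that of $\bar A$. ∎

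To bound the excess of a network we use *twists*. Let $\mathcal E$ be a division ring with $K$ in its centre, and let $\lambda_e\in\mathcal E\setminus\{0\}$ for each edge. Let $\operatorname{nul}_\lambda(N)$ be the right $\mathcal E$-dimension of the space of families $x_v\in U_v\otimes\mathcal E$ with $\alpha_ex_u=\lambda_e\beta_ex_v$ for all edges. Counting unknowns and equations in a subnetwork gives
$$\operatorname{ex}(N)\le\operatorname{nul}_\lambda(N).\tag{3}$$

**Definition 4.4 (Network of an Action).** Let $S$ be the standard generating set of $\Gamma$. Let $B$ be a ball of positive radius around $1$ in the word metric that contains the support of $A$.

The network $N(\Omega)$ has vertex set $\Omega$, and an edge labelled $s$ from $\omega$ to $\omega s$ for all $\omega\in\Omega$ and $s\in S$. Every vertex has the space
$$U:=\Big\{x\in(K^b)^B\ \Big|\ \sum_\gamma A_\gamma x(\gamma)=0\Big\}.$$
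An edge labelled $s$ has the space $(K^b)^{B\cap sB}$ and the maps $(\alpha x)(\gamma)=x(\gamma)$ and $(\beta x)(\gamma)=x(s^{-1}\gamma)$.

**Lemma 4.5.** *Let $\lambda$ twist every edge by its label, viewed as an element of $\mathcal D$. For $|\Omega|=n$ we have*
$$\operatorname{nul}(N(\Omega))=n(b-\rho(A))+\delta(\Omega),\qquad\operatorname{nul}_\lambda(N(\Omega))=n(b-\rho(A)).$$

*Proof.* The edge equations say that $x_\omega(\gamma)=x_{\omega s}(s^{-1}\gamma)$ whenever $s\in S\cup S^{-1}$ and $\gamma,s^{-1}\gamma\in B$. By induction on word length, they are equivalent to $x_\omega(\gamma)=f(\omega\gamma)$, where $f(\omega):=x_\omega(1)$. So the solutions correspond to $\ker A_\Omega$, which gives the first identity.

In the same way, twisted solutions have the form $x_\omega(\gamma)=\gamma f(\omega\gamma)$, where $f\colon\Omega\to\mathcal D^b$ satisfies
$$\sum_\gamma A_\gamma\,\gamma f(\omega\gamma)=0\quad\text{for all }\omega.\tag{4}$$
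Let $f(\omega,\tau)$ be the coefficient of $\tau\in\Gamma$ in $f(\omega)$, and put $\tilde f(\eta,\tau):=f(\eta\tau^{-1},\tau)$. Finite unions of well-ordered sets are well-ordered, so $f\mapsto\tilde f$ is a bijection of $(\mathcal D^b)^\Omega$.

The coefficient of $\tau$ in (4) is $\sum_\gamma A_\gamma\tilde f(\omega\tau,\gamma^{-1}\tau)$. Hence (4) holds exactly when $A\tilde f(\eta)=0$ for all $\eta\in\Omega$. The latter system has a solution space of $\mathcal D$-dimension $n(b-\rho(A))$.

Let $H$ be the kernel of the action. The bijection is right linear over $K((H))$, so the two solution spaces have the same dimension over $K((H))$. Since $\mathcal D$ has finite dimension $[\Gamma:H]$ over $K((H))$, they also have the same dimension over $\mathcal D$. ∎

*Proof of Theorem 1.1 (i).* Let $\Gamma$ be free of rank $d$. By Lemma 4.3 assume $K=\mathbb F_q$. The network $N(\Omega_n)$ is a random $n$-lift of the network of the one-point action. By (3) and Lemma 4.5, that network has excess at most $b-\rho(A)$.

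Theorem 1.7 (i) now gives $\mathbb E[q^{\delta(\Omega_n)}]\le n^C$. Markov's inequality yields the first bound.

For the second bound, (3) and Lemma 4.5 show that $N(\Omega)$ satisfies $\operatorname{nul}-\operatorname{ex}\ge\delta(\Omega)$. This network has $dn$ edges, and it determines the action if its ends are ordered by label and direction. By Theorem 1.7 (ii) with $\ell=b|B|$, at most $C^nn^{dn-t/\ell}$ actions have defect at least $t$. The total number of actions is $(n!)^d\ge(n/\mathrm e)^{dn}$. ∎

## 5 Random Covers of Surfaces

Let $\Gamma$ be a surface group of genus $g\ge2$. The graph underlying $N(\Omega)$ is the $1$-skeleton of a closed, possibly disconnected surface with $n$ vertices, $2gn$ edges and $n$ faces. The boundary of each face spells the defining relator. Distances between faces are measured in the dual graph.

Theorem 1.7 (ii) cannot be applied directly, since $N(\Omega)$ has $2gn$ edges while there are only about $n^{(2g-1)n}$ actions. We have to remove almost $n$ edges without letting $\ell$ grow too much. This takes three ingredients.

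**Ingredient 1: Two facts about random actions.** The formula of Hurwitz and Mednykh (see [MP23]) states that the number of actions on $[n]$ is $(n!)^{2g-1}\sum_\pi(\dim\pi)^{2-2g}$, where $\pi$ ranges over the irreducible complex representations of the symmetric group. In particular, there are at least $(n/\mathrm e)^{(2g-1)n}$ actions.

Magee and Puder [MP23] proved that for each fixed $\gamma\ne1$, the expected number of fixed points of $\gamma$ in $\Omega_n$ is $O(1)$.

**Ingredient 2: A sparse net of faces.** Let $\kappa(r)$ be the number of faces in a ball of radius $r$ in the universal cover. The dual graph of the universal cover is a Cayley graph of $\Gamma$, so $\kappa$ grows exponentially.

**Lemma 5.1.** *For fixed $r$, whp there is a set $Z$ of at most $2n/\kappa(r)$ faces such that every face is within distance $2r$ of $Z$.*

*Proof.* Take a maximal set $Z$ of faces with pairwise distances greater than $2r$. Every face is within distance $2r$ of $Z$, and the balls of radius $r$ around its members are disjoint. So at most $n/\kappa(r)$ of these balls have the full size $\kappa(r)$.

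Index the faces by their base vertices. The ball around the face $\omega$ is smaller only if $\omega$ is fixed by one of finitely many non-trivial group elements, which depend only on $r$. By Ingredient 1 and Markov's inequality, whp there are at most $n/\kappa(r)$ such faces. ∎

**Ingredient 3: Rerouting with low congestion.**

**Lemma 5.2.** *Fix $R\ge1$ and put $\ell=(2R+1)b|B|$. There are constants $\Delta$ and $C$ with the following property. Suppose every face of an action $\Omega$ on $[n]$ is within distance $R$ of a set $Z$ of faces. Then there is a network*
$$N'\in\mathcal N\big(n,(2g-1)n+|Z|,\Delta,\ell\big)\quad\text{with}\quad\operatorname{nul}(N')-\operatorname{ex}(N')\ge\delta(\Omega).$$
*Each network is obtained in this way from at most $C^n$ actions.*

*Proof.* For every face $f\notin Z$, choose an adjacent face closer to $Z$ as its parent, and an edge $e_f$ between the two. This makes the faces a forest of depth at most $R$ with root set $Z$. The $n-|Z|$ edges $e_f$ are distinct. The other $(2g-1)n+|Z|$ edges form the *spine*.

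We give every edge $e$ a *route*, which is a walk in the spine from the tail of $e$ to its head. A spine edge is its own route. The remaining routes are defined from the leaves upwards. The route of $e_f$ follows the rest of the boundary of $f$, and replaces the edge $e_{f'}$ of each child $f'$ by the route of $e_{f'}$, traversed in the appropriate direction.

By induction, the routes have two properties.

(a) The labels along the route of $e$, inverted on backward steps, multiply in $\Gamma$ to the label of $e$.

(b) The route of $e_f$ makes exactly one step for each side of $f$, or of a descendant of $f$, that lies on the spine.

A spine edge forms two sides of faces. Each face has at most $R$ ancestors outside $Z$, counting itself. By (b), all routes together traverse a given spine edge at most $2R+1$ times. The lengths of the routes are bounded in terms of $g$ and $R$.

Subdivide each edge $e$ of $N(\Omega)$ into a path as long as its route. Each new edge gets the space $W_e$, and each new vertex gets the space $W_e$ with identity maps. Lay these paths along their routes, directing each step like the spine edge beneath it.

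Now take the direct sum of all vertex spaces lying over the same vertex, and of all edge spaces lying over the same spine edge. This defines a network $N'$ on the spine. Its edge spaces have dimension at most $\ell$, its degrees are at most $4g$, and its vertex spaces have dimension at most $\dim U+4g\ell$.

The new vertices only pass values along, so $\operatorname{nul}(N')=\operatorname{nul}(N(\Omega))$. Next, twist each spine edge by its label. By (a), eliminating the new vertices from the twisted system gives exactly the twisted system of $N(\Omega)$. So (3) and Lemma 4.5 yield
$$\operatorname{ex}(N')\le n(b-\rho(A))=\operatorname{nul}(N')-\delta(\Omega).$$

Finally, the action can be recovered from $N'$ if we know, for each pair $(\omega,s)$, which end its route takes at each step. An end is specified by its index in the list at the current vertex. So there are boundedly many possibilities per pair and at most $C^n$ in total. ∎

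*Proof of Theorem 1.1 (ii).* By Lemma 4.3 assume that $K$ is finite. Put $R=2r$ and $\ell=(4r+1)b|B|$. Since $\ell$ is linear in $r$ and $\kappa(r)$ is exponential, we can fix $r$ with
$$\frac{2}{\kappa(r)}\le\frac{\varepsilon}{2\ell}.$$

Consider the actions with $\delta(\Omega)\ge\varepsilon n$ that admit a set $Z$ as in Lemma 5.1. By Lemma 5.2 and Theorem 1.7 (ii), summed over the possible values of $|Z|$, their number is at most
$$C^n\,n^{(2g-1)n+2n/\kappa(r)-\varepsilon n/\ell}\le C^n\,n^{(2g-1)n-\varepsilon n/(2\ell)}$$
for some $C$ independent of $n$. By Ingredient 1, this is a vanishing fraction of all actions. By Lemma 5.1, so are the actions that admit no such $Z$. ∎

## 6 Graphs with Prescribed Degrees

*Proof of Theorem 1.3.* Fix $\varepsilon>0$. For a large constant $\Delta$, at most $\varepsilon n$ vertices have degree above $\Delta$. Condition on the edges at these vertices and delete them. This changes the rank and $2\mu(G)$ by at most $2\varepsilon n$ each, and the remaining graph is uniform given its degrees.

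So we may assume that all degrees are at most $\Delta$. We may also assume that there are $m\ge\varepsilon n$ edges, since otherwise both quantities are at most $2\varepsilon n$. For such degree sequences, the configuration model [Bol80] shows that there are at least $C^{-n}n^m$ graphs. It also shows that the expected number of cycles of any fixed length is bounded. Both estimates are uniform in the sequence.

Let $M$ be a symmetric matrix whose non-zero entries correspond exactly to the edges of $G$.

**Upper bound.** The rank of a symmetric matrix is attained by a non-singular principal submatrix. A non-zero term of its determinant covers $\operatorname{rank}M$ vertices by disjoint edges and cycles. Hence $\operatorname{rank}M$ exceeds $2\mu(G)$ by at most the number of these cycles. At most $\varepsilon n$ of them are longer than $1/\varepsilon$, and whp $G$ has only $o(n)$ cycles of length at most $1/\varepsilon$.

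**Lower bound.** We may assume that $K$ is finite. Indeed, the adjacency rank depends only on the prime field, and its value over $\mathbb Q$ is at least its value over $\mathbb F_2$.

Direct the edges of $G$ arbitrarily and define a network $N$ on $G$ by
$$U_v=\Big\{\big(x_v,(x_{vu})_{u\sim v}\big)\ \Big|\ \sum_uM_{vu}x_{vu}=0\Big\},\qquad W_e=K^2.$$
An edge from $u$ to $v$ imposes $(x_u,x_{uv})=(x_{vu},x_v)$. Then $\operatorname{nul}(N)=n-\operatorname{rank}M$.

Twist the edges by independent commuting indeterminates $\lambda_e$. The twisted solutions correspond to the kernel of the matrix $M^\lambda$ that has the entries $M_{uv}\lambda_e$ and $M_{vu}\lambda_e^{-1}$ for each edge $e$ from $u$ to $v$.

We claim that $\operatorname{rank}M^\lambda\ge2\mu(G)$. Let $V'$ be the vertex set of a largest matching. Among the permutations of $V'$ that move every vertex to a neighbour, choose one with the most vertices on cycles of length at least three. Its monomial in the principal minor on $V'$ determines these directed cycles.

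The remaining vertices of $V'$ have a unique perfect matching, since a second one would provide a further cycle of length at least four. So no other permutation has the same monomial, and the minor is non-zero.

By (3), $\operatorname{ex}(N)\le n-2\mu(G)$. Thus $\operatorname{rank}M\le2\mu(G)-\varepsilon n$ implies $\operatorname{nul}(N)-\operatorname{ex}(N)\ge\varepsilon n$. Since $N$ determines $G$, Theorem 1.7 (ii) shows that at most $C^nn^{m-\varepsilon n/2}$ graphs admit such a matrix $M$. This is a vanishing fraction of the graphs with the given degrees. As $\varepsilon$ was arbitrary, the theorem follows. ∎

## 7 Conclusion

Lück approximation holds over every field for random covers of graphs and of closed orientable surfaces of genus at least two. For graphs we also obtained the optimal order of the error. Spatial coupling enters in a single step, where it restarts a stuck peeling process while preserving Hall's condition. The resulting orientations reduce the rest of the proof to counting.

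Two questions remain. First, we do not know whether the defect is $O(\log n)$ for surfaces as well. Second, the counting needs a family of actions that is large on the scale $n^n$, so it says nothing about regular covers. Deciding the case of Cayley graphs of symmetric groups with random generators seems to require another idea.
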